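\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{klem}[theorem]{Key Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\KK}{\mathcal K}
\numberwithin{equation}{section}

\begin{document}
\title{\bf Semialgebraic domains of Kodaira dimension zero and Bergman kernels without zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We attach a Kodaira dimension to each bounded semialgebraic domain in $\C^n$, using the Segre varieties and the Levi ranks of its boundary. We prove that it is never negative, and that it vanishes exactly when the domain is birationally equivalent to a bounded symmetric domain. Every domain that is not of general type is fibered by birationally symmetric ones. As a consequence we obtain a converse to the classical formulas for the Bergman kernel: a bounded domain whose kernel is rational, and has no zeros on some projective model, is birationally a bounded symmetric domain less a null set. No automorphism, curvature condition, boundary smoothness or pseudoconvexity is assumed.
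\end{abstract}

\noindent{\small Keywords. Bergman kernel, bounded symmetric domain, K\"ahler--Einstein metric, Kodaira dimension, Levi form, Segre variety.}

\section{Introduction}

Let $\Omega\subset\C^n$ be a bounded domain, and let $K_\Omega(x,y)$, $y=\bar w$, be its Bergman kernel. We regard the kernel as a holomorphic form of top degree in the variables $(x,y)$. A bar over a variety or a line bundle denotes its complex conjugate, $\cl$ denotes closure, and $\KK_X$ is the canonical class of $X$.

For the unit ball, $1/K_\Omega$ is a multiple of $(1-\sum x_jy_j)^{n+1}$. For the ball of $p\times q$ matrices, Hua's formula gives $\det(I-xy^t)^{p+q}$. The exponent has two meanings. It is the Levi rank of the boundary plus two, and it is also the index of the compact dual. The same coincidence occurs for every bounded symmetric domain. We show that it is the equality case of a general inequality, and that it occurs for no other domain.

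\medskip

Characterizations of model domains by the Bergman kernel have mostly concerned the disc and the ball. Guan and Zhou \cite{GZ} determined the case of equality in Suita's conjecture. Dong \cite{D} gave a variational proof, and characterized the disc less a polar set by the curvature of its Bergman kernel or metric. In higher dimensions the starting point is Lu's theorem \cite{Lu}, which was extended to incomplete metrics in \cite{DW}. Yau \cite{Y} asked whether a complete Einstein Bergman metric forces homogeneity. A domain with such a metric is a ball if it is strongly pseudoconvex \cite{FW,NS,HX} or has real-analytic boundary \cite{HHL}. The preprint \cite{CY} announces the smooth case, and reports a counterexample proposed by Bakkacha to the general statement.

Symmetric domains of higher rank have singular, Levi-degenerate boundaries and lie outside these results. The theorems of Loi and Palmieri \cite{LP} and of Ebenfelt, Treuer and Xiao \cite{ETX} do reach them, but start from a Bergman metric that is already locally that of the model. The solution \cite{OA} of the Koll\'ar--Pardon problem on semialgebraic domains starts from a cocompact group of automorphisms. Rational and algebraic kernels were studied by Bell \cite{B} in the plane, and by Ebenfelt, Xiao and Xu \cite{EXX1,EXX2} for smooth boundaries, where the kernel of lowest degree is that of the ball.

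\medskip

We begin by recognizing the symmetric domains from their boundaries alone. By a \emph{semialgebraic domain} we mean a bounded, connected, open semialgebraic set $\Omega\subset\C^n$ that equals the interior of its closure. Then $\partial\Omega$ has real dimension $2n-1$ at each of its points. Hence the Zariski closure of $\{(z,\bar z):z\in\partial\Omega\}$ is a hypersurface $\{f_1\cdots f_k=0\}$, where the polynomials $f_i(x,y)$ are irreducible and the $f_i(z,\bar z)$ are real. We call the $f_i$ the \emph{faces} of $\Omega$. Let $r_i$ be the generic rank of the Levi form on the $i$-th face.

The hypersurfaces $\{f_i(\cdot,y)=0\}$ are the Segre varieties of that face. Choose a projective manifold $X$, birational to $\C^n$, on which the linear system spanned by the polynomials $f_i(\cdot,y)$ becomes base point free for each $i$. Let $L_i$ be the corresponding line bundle, and put
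\begin{equation}\label{def}
L:=\sum_i(r_i+2)L_i,\qquad \kappa(\Omega):=\kappa(X,\KK_X+L)\in\{-\infty,0,1,\dots,n\},
\end{equation}
where $\kappa(X,\cdot)$ is the Iitaka dimension. A further blow-up adds only an effective exceptional divisor to $\KK_X+L$, so $\kappa(\Omega)$ does not depend on $X$. We call it the \emph{Kodaira dimension} of $\Omega$.

Two open subsets $\Omega,\Omega'$ of algebraic varieties are \emph{birationally equivalent} if some isomorphism $V\to V'$ of dense Zariski open sets maps $\Omega\cap V$ onto $\Omega'\cap V'$. A bounded symmetric domain $\Omega_0$ is always taken inside its compact dual $X_0$, by the Borel embedding.

\begin{theorem}\label{main}
Every semialgebraic domain $\Omega\subset\C^n$ satisfies $\kappa(\Omega)\geq0$; in fact $H^0(X,\KK_X+L)\neq0$. Furthermore, the following are equivalent:
\begin{enumerate}
\item[(i)] $\kappa(\Omega)=0$;
\item[(ii)] $\Omega$ is birationally equivalent to a bounded symmetric domain;
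\item[(iii)] $K_\Omega$ is rational, and there is a normal projective variety $Y$, birational to $\C^n$, such that the form $K_\Omega$ has no zeros on $Y_{\rm reg}\times\overline{Y}_{\rm reg}$.
\end{enumerate}
\end{theorem}

\noindent{\bf Remarks.}
\begin{enumerate}
\item[(a)] In (iii), ``no zeros'' means that the divisor of the rational form consists of poles only. This cannot be omitted. Non-symmetric homogeneous Siegel domains have rational kernels, and their Bergman metrics are even Einstein.

\item[(b)] Condition (i) mentions neither a metric nor a group, and the proof has to produce both. Let $g$ be the complex Hessian of $-\sum(r_i+2)\log|f_i|$. The argument runs as follows:
\[
\text{(i)}\ \Longrightarrow\
\begin{array}{c} g\text{ is Einstein, and}\\ g^{-1}\text{ has no poles}\end{array}
\ \Longrightarrow\ \text{Key Lemma \ref{key}}\ \Longrightarrow\ \text{(ii)}.
\]

\item[(c)] The inequality is a Hermitian counterpart of B.~Segre's theorem that a form divides its Hessian to an order given by its dual defect. Zak deduced a degree bound from that theorem, and conjectured that the equality cases come from Jordan algebras; see \cite[Example 6.4]{T} and \cite{FL}. That a polynomial inverse differential signals a Jordan structure is an idea of McCrimmon \cite{Mc}. Those statements concern homogeneous functions on a vector space, whereas we have no dilations or translations to start from.
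\end{enumerate}

We next drop all assumptions on the boundary.

\begin{theorem}\label{berg}
Let $\Omega\subset\C^n$ be any bounded domain that satisfies Condition (iii). Then $Y$ is isomorphic to the compact dual of a bounded symmetric domain $\Omega_0$, in such a way that $K_\Omega=K_{\Omega_0}$. For some dense Zariski open set $V$ common to $\C^n$ and $Y$, the set $\Omega\cap V$ is $\Omega_0$ less a relatively closed null set. This set can be taken pluripolar if $\Omega$ is pseudoconvex.
\end{theorem}

Thus the absence of zeros implies both properties in Yau's problem, the Einstein equation and (birational) homogeneity. We do not settle that problem itself. Nor do we answer the question of Loi, Mossa and Zuddas \cite{LMZ} on Bergman duals, where a negative power of the kernel is a polynomial, because zeros at infinity are not excluded there.

Symmetric domains also govern the intermediate values of $\kappa$.

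\begin{theorem}\label{fib}
Let $\Omega\subset\C^n$ be a semialgebraic domain with $\kappa(\Omega)<n$. There are a dense Zariski open set $V\subset\C^n$ and a dominant morphism $\pi:V\to B$, with $\dim B=\kappa(\Omega)$, that have the following property. For almost every $b\in B$, each connected component of $\Omega\cap\pi^{-1}(b)$ is birationally equivalent to a bounded symmetric domain of dimension $n-\kappa(\Omega)$.
\end{theorem}

Section \ref{S2} proves the inequality in Theorem \ref{main}. Section \ref{S3} gives a local criterion for a K\"ahler--Einstein metric to be symmetric, and Section \ref{S4} applies it in Kodaira dimension zero. The three theorems are proved in Section \ref{S5}. Section \ref{S6} derives sharp degree bounds for boundaries and kernels.

\section{Proof of the inequality $\kappa(\Omega)\geq0$}\label{S2}

Let $X$ be a connected projective manifold of dimension $n\geq1$, with a line bundle $L$. Let $N\neq0$ be a holomorphic section of $L\boxtimes\overline L$ on $X\times\overline X$ that is \emph{Hermitian}, that is, real on the diagonal $\{(x,\bar x)\}$. In local coordinates and frames put
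\begin{equation}\label{g}
g_{jk}(x,y):=-\frac{\partial^2\log N}{\partial x_j\,\partial y_k}.
\end{equation}
A change of frames multiplies $N$ by a function of $x$ and a function of $y$. So $g$ is a well-defined rational section of $T^*_X\boxtimes T^*_{\overline X}$, and $\det g$ is a rational section of $\KK_X\boxtimes\overline{\KK}_X$.

Let $E\subset X\times\overline X$ be an irreducible hypersurface with reduced local equation $f$. Denote by $\nu(E)$ the generic rank along $E$ of the $(n+1)\times(n+1)$ matrix
\[
M_f:=\begin{pmatrix} f& f_{y_k}\\ f_{x_j}& f_{x_jy_k}\end{pmatrix}.
\]
This rank does not depend on $f$ or on the coordinates. If $E$ complexifies a real hypersurface of generic Levi rank $r$, then $M_f$ is the bordered Levi matrix, and $\nu(E)=r+2$.

\begin{lemma}\label{pole}
If $E$ is a component of $\dv N$, then $\ord_E\det g\geq-\nu(E)$. If equality holds, then $g^{-1}$ has no pole along $E$.
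\end{lemma}

\begin{proof}
Near a general point of $E$ write $N=f^m$, with $f$ a reduced equation of $E$. The Schur complement of the entry $f$ in $M_f$ is
\[
S=\bigl(f_{x_jy_k}-f_{x_j}f_{y_k}/f\bigr)=-\frac fm\,g .
\]
Hence $\det M_f=f\,(-f/m)^n\det g$. When this is not identically zero, $S^{-1}$ is the lower right block of $M_f^{-1}$.

The germs of meromorphic functions without pole along $E$ form a discrete valuation ring. Over this ring the Smith normal form of $M_f$ has $\nu=\nu(E)$ unit entries, and its other $n+1-\nu$ diagonal entries are divisible by $f$. Thus $\ord_E\det M_f\geq n+1-\nu$, which is the stated inequality. If equality holds, each of those entries has order exactly one. Then $fM_f^{-1}$ has no pole along $E$, and neither has $g^{-1}=-fS^{-1}/m$.
\end{proof}

The next definition covers both a domain and its slices.

\begin{definition}\label{adm}
The data $(X,L,N,\omega)$ are \emph{admissible} if $L$ is base point free and the following hold.
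\begin{enumerate}
\item[(A)] Each component $E$ of $\dv N$ has multiplicity at least $\nu(E)$.
\item[(B)] A dense Zariski open set $V\subset X$ is identified with $A\cap\{h\neq0\}$, where $A\subset\C^M$ is an affine variety and $h$ is a polynomial. The set $\omega\subset V$ is nonempty, open, connected and bounded in $\C^M$, and $N(x,\bar x)=0$ on its boundary in $V$.
\end{enumerate}
\end{definition}

Condition (B) survives shrinking $V$, since removing a complex hypersurface does not disconnect $\omega$.

A semialgebraic domain gives admissible data as follows. Take $X$ and $L$ as in \eqref{def}. Each $f_i$ is a Hermitian section of $L_i\boxtimes\overline{L}_i$. Its divisor $E_i$ is irreducible, because an additional component would be pulled back from one factor and would give base points. So we may take
\begin{equation}\label{N}
N=\prod_if_i^{\,r_i+2},\qquad \omega=\Omega\cap V,
\end{equation}
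where $V=\{h\neq0\}$ is any dense Zariski open set of this form common to $\C^n$ and $X$. The first assertion of Theorem \ref{main} is therefore contained in the next result.

\begin{pro}\label{nonvan}
For admissible data, $g(p,\bar p)$ is positive definite at some $p\in\omega$, and $L$ is big. Moreover, $N\det g$ is a nonzero holomorphic section of $(\KK_X+L)\boxtimes\overline{(\KK_X+L)}$. In particular, $H^0(X,\KK_X+L)\neq0$.
\end{pro}

\begin{proof}
Shrink $V$ so that $L$ is trivial on it. Then $N$ is a regular function on $V\times\overline V$. Let $z$ denote the coordinates of $\C^M$. For large $k$, the function
\[
|h(x)|^{2k}\,|N(x,\bar x)|\,e^{|z(x)|^2}
\]
extends continuously to the compact closure of $\omega$ in $A$, and vanishes on its boundary. It is not identically zero, so it has a positive maximum at some $p\in\omega$. The complex Hessian of its logarithm is nonpositive there. This says that $g(p,\bar p)\geq\partial\bar\partial|z|^2>0$.

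The map $x\mapsto\partial_y\log N(x,\bar p)$ has Jacobian matrix $-g$, and it factors through the morphism defined by $|L|$. That morphism is thus an immersion at $p$, so $L$ is big. Finally, $\det g\not\equiv0$, and $N\det g$ has no poles by (A) and Lemma \ref{pole}.
\end{proof}

\section{Proof of the Key Lemma}\label{S3}

This section is local. Let $\phi(x,y)$ be holomorphic near $(p,\bar p)$ and real on the diagonal. Suppose that $g=(\phi_{x_jy_k})$ is positive definite on the diagonal, where it defines a K\"ahler metric. For fixed $y$, consider the functions and vector fields
\begin{equation}\label{xi}
b_k(x,y):=\frac{\partial\phi}{\partial y_k},\qquad
\xi_k^y:=\sum_j(g^{-1})_{kj}(x,y)\frac{\partial}{\partial x_j}.
\end{equation}
Up to an affine change, $b(\cdot,y)$ is Bergman's representative coordinate. Since $\xi^y_kb_l=\delta_{kl}$, the $\xi_k^y$ are its coordinate vector fields.

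\begin{klem}\label{key}
Suppose that $\det g=e^\phi$. Suppose also that all the fields $\xi^y_k$, for $y$ near $\bar p$, lie in one finite-dimensional Lie algebra $\mathfrak g$ of holomorphic vector fields on a connected neighborhood of $p$. Then the metric is locally symmetric near $p$.
\end{klem}

The use of Bochner coordinates together with the Einstein equation follows Hulin \cite{Hu}. For the link between graded Lie algebras of vector fields and symmetric spaces, see Kobayashi and Nagano \cite{KN}.

\begin{proof}
The hypotheses hold at all points near $p$, so it is enough to prove that $\nabla R=0$ at $p$. They are preserved by a change of coordinates, if we take $\phi=\log\det g$ in the new ones. Choose Bochner coordinates centered at $p$, so that $g(x,0)=g(0,y)=I$. Then $\phi(x,0)=\phi(0,y)=0$, and
\[
\phi=\sum_jx_jy_j+\sum_{s,t\geq2}\phi_{s,t},
\]
where $\phi_{s,t}$ has degree $s$ in $x$ and degree $t$ in $y$. Put
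\[
\tau_{abc,jl}:=\phi_{x_ax_bx_cy_jy_l}(0,0).
\]
This tensor is symmetric in $a,b,c$ and in $j,l$. By reality, $\phi_{x_jx_ly_ay_by_c}(0,0)=\overline{\tau_{abc,jl}}$. Up to sign these numbers are the components of $\nabla R$ at $p$, so we must show that $\tau=0$. Write $\partial_j=\partial/\partial x_j$.

\medskip
Step {\bf 1}) \emph{The algebra $\mathfrak g$ is graded.} Differentiating $\log\det g=\phi$ in $y_j$ at $y=0$ gives
\begin{equation}\label{ein}
\sum_k\phi_{x_ky_ky_j}(x,0)=x_j .
\end{equation}
As $\mathfrak g$ is finite-dimensional, it contains all $y$-derivatives of the $\xi_k^y$. So it contains $\xi^0_k=\partial_k$. By \eqref{ein} it also contains the Euler field
\[
\mathcal E:=\sum_jx_j\partial_j=-\sum_k\frac{\partial\xi^y_k}{\partial y_k}\Big|_{y=0}.
\]
The operator $\operatorname{ad}\mathcal E$ multiplies a homogeneous field of degree $i+1$ by $i$. Applying polynomials in $\operatorname{ad}\mathcal E$ to Taylor series, we see that the elements of $\mathfrak g$ are polynomial fields whose homogeneous parts lie in $\mathfrak g$. Thus $\mathfrak g=\bigoplus_{i\geq-1}\mathfrak g_i$, where $\mathfrak g_{-1}$ is spanned by the $\partial_m$. We identify $\mathfrak g_0$ with a Lie algebra of matrices.

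\medskip
Step {\bf 2}) \emph{Elements built from $\tau$.} Every term of $g-I$ has degree at least one in each of $x$ and $y$. Hence $g^{-1}$ agrees with $-g$ in bidegrees $(2,1)$ and $(1,2)$. The part of $\xi^y_k$ of bidegree $(2,1)$ shows that
\[
\eta_{kl}:=\frac12\sum_{a,b,j}\tau_{abk,jl}\,x_ax_b\,\partial_j\in\mathfrak g_1 .
\]
So $S_{mk,l}:=[\partial_m,\eta_{kl}]$ lies in $\mathfrak g_0$. Its matrix has $(j,a)$ entry $\tau_{amk,jl}$.

Next, differentiate the part of $\xi_l^y$ of bidegree $(1,2)$ in $y_m$ and $y_k$. Up to sign we get the matrix with $(j,a)$ entry $\overline{\tau_{jmk,al}}$, which is the adjoint $S_{mk,l}^*$. So this matrix also lies in $\mathfrak g_0$. Let $\mathfrak h\subset\mathfrak g_0$ be the Lie algebra generated by all $S_{mk,l}$ and $S_{mk,l}^*$.

\medskip
Step {\bf 3}) \emph{The algebra $\mathfrak h$ is semisimple or zero.} It is closed under adjoints, so it is the complexification of a subalgebra of $\mathfrak u(n)$. Thus it is reductive, and its center $\mathfrak z$ consists of commuting normal matrices. After a unitary change of coordinates, the joint eigenspaces of $\mathfrak z$ are spanned by blocks of coordinate vectors.

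Each $S_{mk,l}$ preserves these eigenspaces. So $\tau_{amk,jl}=0$ unless $a$ and $j$ are in the same block. By the symmetry of $\tau$, it vanishes unless all five indices are in one block. Therefore $S_{mk,l}$ is zero on all eigenspaces except possibly one. The quadratic part of \eqref{ein} gives
\[
\tr S_{mk,l}=\sum_j\tau_{jmk,jl}=0 .
\]
Hence the generators of $\mathfrak h$, and then all its elements, have trace zero on each eigenspace. As $\mathfrak z$ acts there by scalars, $\mathfrak z=0$.

\medskip
Step {\bf 4}) \emph{Conclusion.} Let $\beta$ be the Killing form of $\mathfrak g$, and let $\mathfrak r$ be its kernel. By Cartan's criterion $\mathfrak r$ is a solvable ideal. For $P,Q\in\mathfrak g_0$ we have $\beta(\mathcal E,[P,Q])=\beta([\mathcal E,P],Q)=0$. By Step 3, $\beta(\mathcal E,\mathfrak h)=0$. It follows that
\[
\beta(\eta_{kl},\partial_m)=\beta([\mathcal E,\eta_{kl}],\partial_m)
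=-\beta(\mathcal E,S_{mk,l})=0 .
\]
The grading gives $\beta(\eta_{kl},\mathfrak g_i)=0$ for $i\neq-1$. Thus $\eta_{kl}\in\mathfrak r$, and so $S_{mk,l}\in\mathfrak r\cap\mathfrak h$. This intersection is a solvable ideal of $\mathfrak h$, and is zero by Step 3. Hence $\tau=0$.
\end{proof}

\section{Results in Kodaira dimension zero}\label{S4}

Let $\Omega_0\Subset\C^n\subset X_0$ be a bounded symmetric domain in its Harish-Chandra and Borel embeddings. Let $g_0$ be its polarized Bergman metric, and let $G_0$ be the identity component of its automorphism group. We use the following classical facts \cite{Lo,W}.
\begin{enumerate}
\item[(S1)] $N_0:=1/\det g_0$ is a constant multiple of $1/K_{\Omega_0}$. It is a holomorphic anticanonical section on $X_0\times\overline{X}_0$, and $N_0(x,\cdot)\not\equiv0$ for every $x$. The group $G_0$ acts on $X_0$ and preserves $\Sigma:=\{x:N_0(x,\bar x)=0\}$. The convex domain $\Omega_0$ is a $G_0$-orbit and a component of $X_0\setminus\Sigma$.
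\item[(S2)] For $w\in\Omega_0$, the map $x\mapsto\partial_y\log N_0(x,\bar w)$ is a biholomorphism from $\{N_0(\cdot,\bar w)\neq0\}$ onto $\C^n$. (For $w=0$ it is the Harish-Chandra chart, up to a linear map.)
\item[(S3)] (Polysphere theorem.) There is a submanifold $(\PP^1)^\ell\subset X_0$, meeting $\Omega_0$ in the polydisc, on which $SU(1,1)^\ell$ acts in the standard way through $G_0$. Each point of $\cl\Omega_0$ can be moved into the closed polydisc by $G_0$.
\end{enumerate}

A \emph{birational contraction} is a birational map whose inverse contracts no divisor. We need one result of Birkar, Cascini, Hacon and McKernan \cite[Theorem 1.2 and Corollary 3.9.2]{BCHM}. Let $(X,\Delta)$ be a projective klt pair, with $\Delta$ a big $\mathbb Q$-divisor and $\KK_X+\Delta$ pseudoeffective. Then there is a birational contraction to a normal projective variety on which the push-forward of $\KK_X+\Delta$ is semiample and has the same Iitaka dimension.

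\begin{pro}\label{zero}
Let $(X,L,N,\omega)$ be admissible, with $\kappa(X,\KK_X+L)=0$. Let $Z$ be the unique member of $|\KK_X+L|$.
\begin{enumerate}
\item[1)] Some birational contraction $X\dashrightarrow Y$, with $Y$ normal and projective, contracts every component of $Z$.
\item[2)] For any such $Y$, there are a bounded symmetric domain $\Omega_0$ and an isomorphism $Y\cong X_0$ under which $g=g_0$, and $\omega\cap V'=\Omega_0\cap V'$ for some dense Zariski open set $V'$ common to $X$ and $X_0$.
\end{enumerate}
\end{pro}

\begin{proof}
{\bf 1)} Let $\Delta$ be half of a general member of $|2L|$. By Bertini's theorem $(X,\Delta)$ is klt. By Proposition \ref{nonvan}, $\Delta$ is big and $\KK_X+\Delta\sim_{\mathbb Q}Z\geq0$. On the model given by \cite{BCHM}, the push-forward of $Z$ is effective and semiample of Iitaka dimension zero. So it is zero.

\medskip
{\bf 2)} Step {\bf 1}) \emph{The metric is locally symmetric.} Let $\zeta$ be a section with divisor $Z$. By Proposition \ref{nonvan} and the K\"unneth formula,
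\begin{equation}\label{MA}
N\det g=c\,\zeta(x)\bar\zeta(y),\qquad c\neq0 .
\end{equation}
Thus $N_1:=1/\det g$ is a holomorphic anticanonical section on the product of $X\setminus Z$ with its conjugate. There it has the same zeros as $N$, and $g=-\partial_x\partial_y\log N_1$.

On this product $g^{-1}$ is holomorphic. This is clear off $\dv N$. Along a component $E$ of multiplicity $m$, \eqref{MA} and (A) give $\ord_E\det g=-m\leq-\nu(E)$. So the equality case of Lemma \ref{pole} applies.

Outside a set of codimension two, $Y$ is isomorphic to an open subset of $X\setminus Z$. Hence $N_1$ and $g^{-1}$ extend holomorphically to $Y_{\rm reg}\times\overline Y_{\rm reg}$. Fix a dense Zariski open set $V'\subset V\setminus Z$ common to $X$ and $Y$. By Proposition \ref{nonvan} we can choose $p\in\omega\cap V'$ with $g(p,\bar p)>0$.

Take $\phi=-\log N_1$ in \eqref{xi}, so that $\det g=e^\phi$. The $\xi_k^y$ are holomorphic vector fields on $Y_{\rm reg}$. Since $Y$ is normal and projective, such fields form the Lie algebra of $\operatorname{Aut}(Y)$. This algebra is finite-dimensional, and its elements are complete on $Y_{\rm reg}$. By Key Lemma \ref{key}, $g$ is locally symmetric near $p$. It satisfies $\operatorname{Ric}=-g$, so it is locally holomorphically isometric to the Bergman metric of a bounded symmetric domain $\Omega_0$. We use the isometry to identify a neighborhood of $p$ with an open subset of $\Omega_0$. Then $N_1=N_0$ near $(p,\bar p)$.

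\medskip
Step {\bf 2}) \emph{The variety $Y$ is the compact dual.} For $y$ near $\bar p$, put
\[
U_y:=\{x\in Y_{\rm reg}:N_1(x,y)\neq0\},\qquad
U^0_y:=\{x\in X_0:N_0(x,y)\neq0\}.
\]
The complete fields $\xi^y_1,\dots,\xi_n^y$ commute, so they generate an action of $\C^n$. As $\det g^{-1}=N_1$, they are independent exactly on $U_y$. This set is connected, so it is a single orbit. From $\xi_k^yb_l=\delta_{kl}$ we get $b(t\cdot x,y)=b(x,y)+t$. Therefore $b(\cdot,y):U_y\to\C^n$ is biholomorphic.

Together with (S2), this extends the local identification to a biholomorphism $\Psi_y:U_y^0\to U_y$. The $\Psi_y$ agree near $p$, hence on their connected overlaps. By (S1), any two points of $X_0$ lie in a common $U^0_y$. So the $\Psi_y$ glue to an injective local biholomorphism $X_0\to Y_{\rm reg}$. Its image is open and compact, so it is all of $Y$. The map is algebraic by Chow's theorem. From now on $Y=X_0$, $N_1=N_0$ and $g=g_0$.

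\medskip
Step {\bf 3}) \emph{The domain.} The set $\omega':=\omega\cap V'$ is connected, and its boundary in $V'$ lies in $\Sigma$. For each component $O$ of $X_0\setminus\Sigma$, the connected set $O\cap V'$ is therefore either contained in $\omega'$ or disjoint from it. It follows that $\Omega_0\cap V'\subset\omega'$. It also follows that $C:=\cl\omega'$ is invariant under the connected group $G_0$.

Suppose that $\omega'\not\subset\Omega_0$. Then $\omega'$ meets $\partial\Omega_0$. By (S3), the interior of $C$ contains a point $(t_1,\dots,t_\ell)$ of the closed polydisc with, say, $|t_1|=1$. So $C$ contains a point with $|t_1|>1$ and $|t_j|<1$ for $j>1$. It contains the $SU(1,1)^\ell$-orbit of this point, as well as $\cl\Omega_0$. Hence $C$ contains the curve $\PP^1\times\{0\}$.

Some $G_0$-translate $\Gamma\subset C$ of this curve passes through $p$. The coordinates $z_j$ from (B) are bounded on $C\cap V'$. As $\Gamma\setminus V'$ is finite, they are constant on $\Gamma\cap V'$. This is impossible, because they embed $V'$ in $\C^M$. Thus $\omega'=\Omega_0\cap V'$.
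\end{proof}

\section{Proofs of Theorems \ref{main}, \ref{berg} and \ref{fib}}\label{S5}

We need the following well-known consequence of the $L^2$ extension theorem.

\begin{lemma}\label{OT}
Let $W\subset\C^n$ be a bounded pseudoconvex domain with a smooth defining function near $q\in\partial W$. Let $r$ be the Levi rank at $q$. Then $K_W(z,\bar z)\geq c\,|z-q|^{-(r+2)}$ for $z$ near $q$ on the inner normal, with $c>0$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the affine subspace through $q$ spanned by the complex normal and $r$ positive eigenvectors of the Levi form. By Ohsawa and Takegoshi \cite{OT}, $K_W\geq cK_{W\cap\Lambda}$ on $W\cap\Lambda$. This slice has dimension $r+1$ and is strongly pseudoconvex at $q$. By \cite[Theorem 3.5.1]{Ho}, its kernel is asymptotic to a positive multiple of $|z-q|^{-(r+2)}$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{berg}]
Write $K=K_\Omega=u/v$ with coprime Hermitian polynomials $u$ and $v$. An irreducible factor of $u$ involving both $x$ and $y$ would vanish somewhere on $V\times\overline V$, for every dense Zariski open $V$. It would therefore give a zero of $K$ on $Y_{\rm reg}\times\overline Y_{\rm reg}$. So we may assume that
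\[
K(x,y)=a(x)\bar a(y)/v(x,y)
\]
for a polynomial $a$. By coprimality, $v(z,\bar w)\neq0$ for $z,w\in\Omega$. Let $W$ be the component of $\{z\in\C^n:v(z,\bar z)>0\}$ that contains $\Omega$.

\medskip
Step {\bf 1}) \emph{The domain $W$ is bounded and pseudoconvex, and $K_W\leq K$ on its diagonal.} We use Calabi's continuation argument \cite{Ca}. The map $w\mapsto k_w:=K(\cdot,\bar w)\in A^2(\Omega)$ is antiholomorphic, and $\langle k_w,k_z\rangle=K(z,\bar w)$. Suppose that it has been continued to a neighborhood of $w_0\in W$. This identity then gives
\[
\|\partial_{\bar w}^\alpha k_{w_0}\|^2=\partial_x^\alpha\partial_y^\alpha K(w_0,\bar w_0).
\]
By Cauchy's estimates for the rational function $K$, the Taylor series of $k_w$ converges on a polydisc whose radius is locally uniform on $W$. So $k_w$ continues along every path in $W$. The continuation is single-valued, because $v(z,\bar w)k_w(z)=a(z)\overline{a(w)}$ for $z\in\Omega$.

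Each $F\in A^2(\Omega)$ now extends to $W$ by $F(w)=\langle F,k_w\rangle$, and
\begin{equation}\label{ext}
|F(w)|^2\leq K(w,\bar w)\,\|F\|^2_{L^2(\Omega)},\qquad w\in W .
\end{equation}
Taking $F=z_j^k$ and letting $k\to\infty$ shows that $W$ is bounded. Taking $F\in A^2(W)$ shows that $K_W\leq K$. Since $\log K(w,\bar w)=\log\|k_w\|^2$ is plurisubharmonic, so is $-\log v(w,\bar w)$ off $\{a=0\}$, and then on all of $W$ by smoothness. This function exhausts $W$, so $W$ is pseudoconvex.

\medskip
Step {\bf 2}) \emph{Orders of the poles.} The interior $\Omega'$ of $\cl W$ is a semialgebraic domain. Each of its faces $f_i$ divides $v$, say to order $m_i$. Near a general point of that face, $v/f_i^{m_i}$ does not vanish and $W$ coincides with $\Omega'$. By Step 1 and Lemma \ref{OT},
\begin{equation}\label{mult}
m_i\geq r_i+2 .
\end{equation}

\medskip
Step {\bf 3}) \emph{We have $\kappa(\Omega')=0$.} Form the data \eqref{N} for $\Omega'$, on a model $X$ with a birational morphism $X\to Y$. The product $NK$ is a rational section of $(\KK_X+L)\boxtimes\overline{(\KK_X+L)}$. By \eqref{mult} and Condition (iii), all its zeros are exceptional over $Y\times\overline Y$. Restricting to $X\times\{y\}$ for general $y$, we get
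\[
\KK_X+L\sim D_+-D_-,
\]
where $D_\pm\geq0$ and $D_+$ is exceptional over $Y$. Hence $\kappa(\Omega')\leq0$, and Proposition \ref{nonvan} gives $\kappa(\Omega')=0$.

The push-forward of $Z+D_-$ to $Y$ is effective and linearly trivial. So it vanishes, and $Z$ is contracted. By Proposition \ref{zero}, $Y=X_0$ and $\Omega'\cap V=\Omega_0\cap V$, where we may take $V$ to be the complement of a hypersurface in $\C^n$. The rational function $\det g/K=(N\det g)/(NK)$ has no poles on $Y\times\overline Y$, so it is constant. Thus $K=cK_{\Omega_0}$ for some $c>0$.

\medskip
Step {\bf 4}) \emph{The missing set.} The subdomain $\Omega_1:=\Omega\cap V$ of $\Omega_0$ has Bergman kernel $cK_{\Omega_0}$, since hypersurfaces are removable for $L^2$ holomorphic forms. The functions $K_{\Omega_0}(\cdot,\bar w)$, $w\in\Omega_1$, span a dense subspace of $A^2(\Omega_0)$. Computing their inner products on both domains, we find
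\[
\int_{\Omega_1}F\overline H=c^{-1}\int_{\Omega_0}F\overline H,\qquad F,H\in A^2(\Omega_0).
\]
Take polynomials in the Harish-Chandra coordinates for $F$ and $H$. By the Stone--Weierstrass theorem, $1_{\Omega_1}=c^{-1}1_{\Omega_0}$ almost everywhere. So $c=1$, and $\Omega_0\setminus\Omega_1$ is a null set.

If $\Omega$ is pseudoconvex, then so is $\Omega_1$. Pflug and Zwonek \cite{PZ} showed that the complement of a bounded pseudoconvex domain is pluripolar near any boundary point at which the Bergman kernel stays bounded. This applies at every point of $\Omega_0\setminus\Omega_1$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
The inequality is Proposition \ref{nonvan}, and (i) $\Rightarrow$ (ii) is Proposition \ref{zero}. The Bergman kernel form is unchanged by birational equivalence. So (S1) gives (ii) $\Rightarrow$ (iii), with $Y=X_0$.

Assume (iii). By Step 4 above, $\Omega$ is dense in $\Omega'$. Each of the two domains is the interior of its closure, so $\Omega=\Omega'$. Step 3 now gives (i).
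\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{fib}]
Take the data \eqref{N}. Since $\kappa(\Omega)\geq0$, the divisor $\KK_X+L$ has an Iitaka fibration \cite[Theorem 2.1.33]{La}. After blowing up $X$, it is a morphism $\pi:X\to B$ with connected fibers and $\dim B=\kappa(\Omega)$. For $b$ outside a countable union of proper subvarieties, the fiber $F=\pi^{-1}(b)$ is smooth, meets $V$, and satisfies $\kappa(F,\KK_F+L|_F)=0$.

By generic smoothness, the reduced divisor $\sum E_i$ cuts a reduced divisor on the general fiber of $X\times\overline X\to B\times\overline B$. A proper subvariety of $B\times\overline B$ meets the diagonal in a null set. So the same holds on $F\times\overline F$ for almost every $b$.

For such $b$, let $E$ be a component of the divisor of $N|_{F\times\overline F}$. Then $E$ has reduced equation $f_i|_{F\times\overline F}$ for one $i$, and its multiplicity is $r_i+2$. In adapted coordinates its bordered matrix is a submatrix of $M_{f_i}$. The latter has rank at most $r_i+2$ at every point of $E_i$. Thus Condition (A) holds on $F$.

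Condition (B) holds for each component $\omega$ of $\Omega\cap V\cap F$, because the boundary of $\omega$ in $V\cap F$ lies in $\partial\Omega$. Proposition \ref{zero}, applied to $F$, completes the proof.
\end{proof}

\section{Application to degree bounds}\label{S6}

\begin{cor}\label{deg}
Let $Y$ be a projective manifold containing $\C^n$ as a Zariski open set, and let $\Omega\subset\C^n$ be a semialgebraic domain. Let $Q_i\subset Y$ be the closure of a general Segre variety of the $i$-th face. Then
\[
\KK_Y+\sum_i(r_i+2)\,Q_i
\]
is linearly equivalent to an effective divisor. It is trivial if and only if $\Omega\subset Y$ is the Borel embedding of a bounded symmetric domain.
\end{cor}

\begin{proof}
Choose $X$ with a birational morphism to $Y$. The class in question is the push-forward of $\KK_X+L$, so it is effective.

If it is trivial, every member of every system $|m(\KK_X+L)|$ is exceptional over $Y$. Then $\kappa(\Omega)=0$, and Proposition \ref{zero} applies to $Y$. The domains $\Omega$ and $\Omega_0$ agree on a dense open subset of $Y=X_0$. Each is the interior of its closure, so they are equal.

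Conversely, for a Borel embedding the form $K_\Omega(\cdot,y)$ has no zeros. By \eqref{mult}, its polar divisor is at least $\sum(r_i+2)Q_i$. So the negative of the class is also effective, and the class is trivial.
\end{proof}

\begin{example}
Take $Y=\PP^n$, and let $d_i$ be the degree of $f_i(x,y)$ in $x$. Then
\[
\sum_i(r_i+2)\,d_i\geq n+1,
\]
with equality only for complex affine images of the ball. Now let $\C^n$ be the space of $p\times q$ matrices, let $Y$ be the Grassmannian, and let $d_i$ be the degree of $Q_i$ in Pl\"ucker coordinates. Then $\sum(r_i+2)d_i\geq p+q$, with equality only for images of the matrix ball under $\operatorname{Aut}(Y)$.
\end{example}

\begin{cor}
Let $\Omega$ be any bounded domain in the space of $p\times q$ matrices. Suppose that $1/K_\Omega(z,\bar w)$ is a linear combination of terms $P(z)\overline{P'(w)}$, where each of $P$ and $P'$ is a product of at most $p+q$ minors. Then, up to a null set, $\Omega$ is the image of the matrix ball under an automorphism of the Grassmannian.
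\end{cor}

\begin{proof}
The anticanonical bundle of the Grassmannian $Y$ is $\mathcal O(p+q)$. So $1/K_\Omega$ is a holomorphic anticanonical section on $Y\times\overline Y$, and Theorem \ref{berg} applies.
\end{proof}

\begin{example}
The Hartogs triangle $\{|z_1|<|z_2|<1\}$ has two Levi-flat faces of degree one, so the inequality on $\PP^2$ is strict. Its Kodaira dimension is nevertheless zero, and $(z_1/z_2,z_2)$ maps it birationally onto the bidisc.

The product of $k$ annuli and $n-k$ discs has Kodaira dimension $k$. Indeed, on $(\PP^1)^n$ the class $\KK_X+L$ has degree $2$ on each annulus factor and degree $0$ on each disc factor. Thus all the values allowed by Theorem \ref{main} occur.
\end{example}

\end{document}
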